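\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\title{Existence of embedded spheres minimizing the Willmore functional in non-compact $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We minimize the Willmore functional $\frac14\int|H|^2$ in non-compact Riemannian $3$-manifolds. First, for every metric on $\R^3$ which is euclidean outside a compact set, we prove that a smooth embedded sphere minimizes among all closed immersed surfaces, of any genus. This removes both smallness assumptions and the curvature assumption from a theorem of Mondino and Schygulla. Second, we consider manifolds whose ends are asymptotically euclidean or of Cartan--Hadamard type. A minimizing sphere exists whenever the infimum is less than $4\pi$, and if there are no closed minimal surfaces then every minimizer is an embedded, strictly mean convex, outward minimizing sphere. Finally, we show by examples that the decay assumption at infinity is sharp and that the condition on the infimum cannot be dropped.
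\end{abstract}

\begin{center}
{\bf AMS subject classification:} 53C42, 53C21, 49Q10, 58E99
\end{center}

\section{Introduction}

This paper continues the study of Willmore minimizers in non-compact $3$-manifolds begun by Mondino and Schygulla \cite{MS}, after the work of Kuwert, Mondino and Schygulla \cite{KMS} on compact ambient spaces. Surfaces will be smooth, closed and connected, of arbitrary topological type. For an immersion $f:\Sigma\to(M,g)$ into a Riemannian $3$-manifold, with mean curvature $H$ (the trace of the second fundamental form $A$), put
$$W(f)=\frac14\int_\Sigma|H|^2\,d\mu,\qquad \beta=\beta(M,g)=\inf_{\Sigma,f}W(f).$$
A \emph{minimizer} is an immersion with $W(f)=\beta$. Small geodesic spheres show that $\beta\le4\pi$.

We treat two problems: compactly supported perturbations of the euclidean metric $\delta$, and manifolds on which only the geometry of the ends is prescribed. For the first one, Theorem 1.1 of \cite{MS} provides an embedding which minimizes $W$ among immersed spheres in $(\R^3,\delta+h)$, where $h$ is supported in a ball of radius $r_0$. It has three hypotheses: $\|h\|_{C^0}$ is small, $r_0\|Dh\|_{C^0}$ is small, and the scalar curvature is positive at some point. None of them is needed, and the competitors need not be spheres.

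\begin{thm}\label{thm:compact}
Let $h$ be a smooth, compactly supported symmetric bilinear form on $\R^3$ such that $\delta+h$ is positive definite. Then there is a smooth embedding $f:\Sp^2\to(\R^3,\delta+h)$ which minimizes $W$ among all closed immersed surfaces.
\end{thm}

In \cite{MS} smallness has two uses. It bounds the area of a minimizing sequence, and it keeps the euclidean Willmore energy below $8\pi$, which excludes branch points and self-intersections. For general metrics, the results known to us concern modified problems. In \cite{KMS}, and in Theorems 1.2 and 1.3 of \cite{MS}, the functional contains the full second fundamental form or an area term, and branching is ruled out by curvature assumptions. Mondino and Rivi\`ere \cite{MR1,MR2} and Chen and Li \cite{CL} add an area term or an area constraint and allow branched spheres. Area-constrained Willmore spheres of small or large area are constructed in \cite{LM,LMS,EK}. The recent preprint \cite{Men} concerns positive Ricci curvature, which is incompatible with the ends considered here.

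For the second problem, call a complete, connected, non-compact $3$-manifold $(M,g)$ without boundary \emph{admissible} if the complement of some compact set consists of finitely many ends, each of one of the following types:

\smallskip
$a)$ the end is isometric to $(\{x\in\R^3:|x|>1\},\delta+h)$, where
\begin{equation}\label{eq:AF}
\lim_{|x|\to\infty}\big(|h(x)|+|x|\,|Dh(x)|\big)=0;
\end{equation}

$b)$ the end is isometric to the complement of a ball in a complete, simply connected $3$-manifold of non-positive sectional curvature.

\begin{thm}\label{thm:main}
Let $(M,g)$ be admissible.
\begin{itemize}
\item[i)] If $M$ contains a closed immersed minimal surface, then $\beta=0$ is attained by an immersed sphere. If $M$ is diffeomorphic to $\R^3$, this sphere can be taken embedded.
\item[ii)] Otherwise $M$ is diffeomorphic to $\R^3$, $\beta$ is positive, and $\beta$ equals the infimum of $W$ over embedded spheres. If $\beta<4\pi$, a minimizer exists. Every minimizer is an embedded sphere with $H>0$, and no surface enclosing it has smaller area.
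\end{itemize}
\end{thm}

Part $i)$ is a known consequence of the work of Meeks, Simon and Yau \cite{MSY}; the new statement is $ii)$. Our last result shows that its hypotheses cannot simply be relaxed.

\begin{thm}\label{thm:sharp}
\begin{itemize}
\item[i)] There is a metric $\delta+h$ on $\R^3$ with $|h|+|Dh|+|D^2h|=O(|x|^{-1})$, and with positive scalar curvature at some point, for which $\beta=0$ is not attained.
\item[ii)] For small $\e>0$, every closed surface in $(\R^3,e^{2v}\delta)$, $v=-\e(1+|x|^2)^{-1/4}$, has $W>4\pi$. This metric satisfies \eqref{eq:AF}, and $\beta=4\pi$ is not attained.
\end{itemize}
\end{thm}

\begin{rem}\rm
Each of the following conditions implies $\beta<4\pi$.
\begin{itemize}
\item The scalar curvature $R$ is positive at a point $\bar x$. Geodesic spheres about $\bar x$ then have $W=4\pi-\frac{2\pi}3R(\bar x)\rho^2+O(\rho^3)$, see \cite{Mon}.
\item $R\ge0$ on an open set where $g$ is not flat, see \cite{MT}.
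\item An end is asymptotically flat in the usual sense, with positive ADM mass. The mass is the limit of $(|S|/16\pi)^{1/2}(1-W(S)/4\pi)$ on large coordinate spheres $S$, see \cite{SWW}.
\end{itemize}
In particular, every asymptotically flat $3$-manifold with $R\ge0$ contains a minimizing sphere, since a flat one is $\R^3$.
\end{rem}

Two comments on the scope are in order. Theorem \ref{thm:compact} also covers non-flat perturbations with $R\le0$, which exist by \cite{Lo}. We do not know whether $\beta<4\pi$ for every non-flat compactly supported perturbation. Should $\beta=4\pi$ occur, the round spheres outside the support of $h$ are minimizers. Also, we do not address the functionals with an area term in \cite{MS}, because our construction may increase area.

The main new step is to enclose an arbitrary surface by an embedded sphere whose energy is almost no larger. Huisken and Ilmanen \cite{HI} observed that passing to the least area hull does not increase $\int H^2$, but that hull need not be a sphere. We instead change the metric conformally in a thin collar so that the surface becomes a barrier, a device of the kind used by Meeks and Yau \cite{MY}, and take the \emph{outermost} minimal surface of the new metric. It consists of spheres. It is also outward minimizing, and this controls both its energy and its area.

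Section 2 proves Theorems \ref{thm:compact} and \ref{thm:main}. We construct the enclosing spheres, show that they neither escape nor shrink, and pass to the limit using \cite{KL,MR1,MR2}. The limit is unbranched because the spheres are embedded, and a second use of the construction shows that it is embedded. Section 3 contains the examples.

\section{Proof of Theorem \ref{thm:compact} and Theorem \ref{thm:main}}

The mean curvature with respect to a unit normal $n$ is $H_n=\dv_\Sigma n$. On the boundary of a domain we use the outer normal $\nu$, and we write $H^\pm=\max(\pm H,0)$. Recall that the mean curvature for the metric $e^{2\psi}g$ is
\begin{equation}\label{eq:conf}
e^{-\psi}(H+2\partial_\nu\psi).
\end{equation}

\subsection{Geometric estimates for enclosing spheres}

Far out, each end of an admissible manifold is foliated by strictly mean convex spheres: coordinate spheres in case $a)$, distance spheres in case $b)$. We call them \emph{leaves}. By the maximum principle, a closed surface which is minimal beyond a leaf does not extend beyond that leaf.

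\begin{lem}\label{lem:HI}
Let $(M,g)$ be admissible.
\begin{itemize}
\item[i)] If $M$ contains no immersed minimal sphere, then it contains no closed minimal surface and is diffeomorphic to $\R^3$.
\item[ii)] If $M$ is diffeomorphic to $\R^3$ and contains a closed minimal surface, then all such surfaces lie in a finite union $E$ of disjoint smooth closed balls with minimal boundary. For every Lipschitz function $\varphi\ge0$ with compact support,
\begin{equation}\label{eq:out}
\int_{\partial E}\varphi\,d\mu\le\int_{M\setminus E}|\nabla\varphi|\,dV .
\end{equation}
\end{itemize}
\end{lem}

\begin{pf}
We use Lemma 4.1 of \cite{HI}, which rests on \cite{MSY} and needs no sign condition on the curvature. In a complete $3$-manifold with asymptotically flat ends, take the closure of the union of all closed immersed minimal surfaces, and let $E$ be its union with its bounded complementary components. Then $\partial E$ is an embedded minimal surface. The metric completion of each component of $M\setminus E$ is diffeomorphic to $\R^3$ minus finitely many open balls with disjoint closures, and its boundary minimizes area in its homology class.

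To apply this, we make each end euclidean far out. Near a distant leaf write $g=dr^2+e^{2w_r}\gamma_r$, where $\gamma_r$ has the area form of the unit sphere; then $\partial_rw_r>0$. Continue $w_r$ and $\gamma_r$ for $r>0$, keeping these two properties, so that $\gamma_r$ is round and $w_r=\log r$ for large $r$. The new ends are foliated by strictly mean convex spheres, so the closed minimal surfaces and the set $E$ do not change.

If $E$ is non-empty, the boundary of the completion gives an immersed minimal sphere. If $E$ is empty, $M$ is diffeomorphic to $\R^3$. This proves $i)$. In $\R^3$ every closed embedded surface separates, so the completion embeds and $E$ is a union of balls. For \eqref{eq:out}, make the modification beyond the support of $\varphi$. Comparing $E$ with $E\cup\{\varphi>s\}$ gives $|\partial E\cap\{\varphi>s\}|\le\mathcal H^2(\{\varphi=s\}\setminus E)$ for almost every $s>0$. Now integrate in $s$ and use the coarea formula.
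\end{pf}

From here until the proofs of the theorems, $(M,g)$ is admissible and diffeomorphic to $\R^3$.

\begin{lem}\label{lem:hull}
Let $\Omega\subset M$ be a compact connected domain with smooth boundary $\Gamma$, and let $\e>0$. There is a smooth embedded sphere $S$ enclosing $\Omega$, minimal outside the $\e$-neighborhood of $\Gamma$, such that
$$W(S)\le\frac14\int_\Gamma(H^+)^2\,d\mu+\e$$
and, for every Lipschitz function $\varphi\ge0$ with compact support,
\begin{equation}\label{eq:area}
\int_S\varphi\,d\mu\le(1+\e)\int_M|\nabla\varphi|\,dV .
\end{equation}
\end{lem}

\begin{pf}
Choose $a\in C^\infty(\Gamma)$ with $a>\frac12H^+$ and $\int_\Gamma a^2<\frac14\int_\Gamma(H^+)^2+\frac\e2$. Extend $a$ to a collar of $\Gamma$ so that it is constant along normal geodesics. Let $t$ be the signed distance to $\Gamma$, positive outside $\Omega$. Fix $\eta\in C_c^\infty(-1,1)$ with $\eta'(0)=1$ and $|\eta'|\le1$. For small $\tau>0$ put
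$$\psi=-\tau\,a\,\eta(t/\tau),\qquad \tilde g=e^{2\psi}g .$$
Then $\psi$ is supported in $\{|t|<\tau\}$, and there
$$|\psi|\le C\tau,\qquad|\nabla\psi|^2\le a^2+C\tau,$$
with $C$ independent of $\tau$. By \eqref{eq:conf}, the $\tilde g$-mean curvature of $\Gamma$ is $e^{-\psi}(H-2a)<0$.

Thus $\Gamma$ and a distant leaf are strict barriers for the region between them. Minimizing $\tilde g$-perimeter among the sets which contain $\Omega$ and lie inside the leaf, we obtain a smooth $\tilde g$-minimal boundary enclosing $\Omega$. Let $E$ be the set given by Lemma \ref{lem:HI} for $\tilde g$. Since $M\setminus E$ is connected, unbounded and disjoint from that boundary, $\Omega\subset E$. Let $S$ bound the ball of $E$ which contains $\Omega$. Rewriting \eqref{eq:out} in terms of $g$, we get
\begin{equation}\label{eq:out2}
\int_S\varphi\,d\mu\le(1+C\tau)\int_{M\setminus\Omega}|\nabla\varphi|\,dV,
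\end{equation}
which implies \eqref{eq:area} for small $\tau$.

Since $S$ is $\tilde g$-minimal, $H_S=-2\partial_\nu\psi$. So $H_S=0$ where $|t|\ge\tau$, and $\frac14H_S^2\le\varphi:=(a^2+C\tau)\zeta(t)$. Here $\zeta=1$ on $[-\tau,\tau]$, $\zeta=0$ outside $[-2\tau,2\tau]$, and $\zeta$ is affine in between. Only the outer half of the collar contributes to the right side of \eqref{eq:out2}, and therefore
$$W(S)\le(1+C\tau)\Big(\frac1\tau\int_{\{\tau<t<2\tau\}}a^2\,dV+C\tau\Big)\le\int_\Gamma a^2\,d\mu+C\tau .$$
It remains to take $\tau$ small.
\end{pf}

We now pass to immersions. Call $f:\Sigma\to M$ \emph{generic} if at each point of $f(\Sigma)$ the normals of the sheets through that point are linearly independent. Generic immersions are open and dense among smooth immersions. Let $U$ be the unbounded component of $M\setminus f(\Sigma)$. A pair $(z,n)$, with $z\in\Sigma$ and $n$ a unit normal at $z$, is \emph{exposed} if $f(z)$ is not a multiple point and $\exp_{f(z)}(sn)\in U$ for all small $s>0$. Define
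$$W^+(f)=\frac14\int_{\{(z,n)\text{ exposed}\}}(H_n^+)^2\,d\mu .$$
Since $H_{-n}=-H_n$, we have $W^+(f)\le W(f)$.

\begin{pro}\label{pro:hull}
Let $f:\Sigma\to M$ be generic and let $\e>0$. There is a smooth embedded sphere $S$ which encloses $f(\Sigma)$, is minimal outside the $\e$-neighborhood of $f(\Sigma)$, satisfies \eqref{eq:area}, and has
$$W(S)\le W^+(f)+\e .$$
In particular $\beta\le W^+(f)$, and $\beta$ is the infimum of $W$ over embedded spheres.
\end{pro}

\begin{pf}
We round off the corners of $\partial U$ and apply Lemma \ref{lem:hull}. Fix a smooth convex function $\chi$ on $[0,\infty)$ with $\chi(1)=1$, $\chi'<0$ on $[0,2)$ and $\chi=0$ on $[2,\infty)$. For small $r>0$ and $x\in U$, let $F(x)$ be the sum of $\chi(|\xi|/r)$ over all normal vectors $\xi$ along $f$ with $|\xi|<2r$ and $\exp\xi=x$.

Cover $f(\Sigma)$ by finitely many open sets, in each of which it consists of at most three sheets whose signed distance functions $t_i$ have uniformly independent gradients. In such a set $F=\sum_i\chi(d_i/r)$, where $d_i=|t_i|$. Writing $\chi_i'=\chi'(d_i/r)$ and using $\chi''\ge0$, we obtain
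$$|\nabla F|\ge\frac cr\sum_i|\chi_i'|,\qquad \nabla^2F\ge-\frac Cr\sum_i|\chi_i'|\,g,$$
with constants independent of $r$. Hence $\Gamma_r=\{x\in U:F(x)=1\}$ is a smooth compact surface, possibly disconnected, within distance $2r$ of $f(\Sigma)$. With respect to $-\nabla F/|\nabla F|$ its mean curvature satisfies
$$H=-\frac{\tr_{\Gamma_r}\nabla^2F}{|\nabla F|}\le C .$$

Consider a point of $\Gamma_r$ where only one term of $F$ is non-zero. It has the form $\exp_{f(z)}(rn)$, and every other sheet is at distance at least $2r$ from it, so $(z,n)$ is exposed. Near this point $\Gamma_r$ is a parallel surface of $f$. Such points therefore contribute at most $W^+(f)+Cr$ to $\frac14\int_{\Gamma_r}(H^+)^2$.

At the remaining points two of the $d_i$ are less than $2r$. Complete the $d_i$ to coordinates in each orthant. Since $F$ is non-increasing in each $d_i$, the surface $\Gamma_r$ is a graph in the direction $\sum_i\partial/\partial d_i$, with slope bounded independently of $r$. The remaining points lie over strips of width $Cr$, so they have area at most $Cr$. As $H\le C$, we conclude that
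$$\frac14\int_{\Gamma_r}(H^+)^2\,d\mu\le W^+(f)+Cr .$$
Let $\Omega$ be the component of $M\setminus\{x\in U:F(x)<1\}$ containing $f(\Sigma)$. Its boundary is a union of components of $\Gamma_r$. For small $r$, Lemma \ref{lem:hull} with $\e/2$ in place of $\e$ gives $S$. The last assertion follows from the density of generic immersions.
\end{pf}

\subsection{A priori bounds for a minimizing sequence}

Inequality \eqref{eq:area} bounds the area of $S$ in every compact set, and bounds it by $Cr^2$ in coordinate balls of radius $r$. We combine this with the vector field from Simon's monotonicity formula \cite{Si}.

\begin{pro}\label{pro:apriori}
Let $S_k$ be embedded spheres which satisfy \eqref{eq:area} with $\e=1$, and suppose that $\limsup_kW(S_k)<4\pi$. Then the $S_k$ lie in a fixed compact set, $\sup_k|S_k|<\infty$ and $\inf_k\diam S_k>0$.
\end{pro}

\begin{pf}
Write $S=S_k$ and take $p\in S$. Let $X$ be a smooth vector field on $M\setminus\{p\}$ with $X=\nabla d/d+O(1)$ near $p$, where $d$ is the distance from $p$. Applying the divergence theorem to $S$ minus a shrinking disc about $p$ gives
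\begin{equation}\label{eq:div}
2\pi=\int_S\big(H\langle X,\nu\rangle-\dv_SX\big)\,d\mu .
\end{equation}
Since $Hy-2y^2\le H^2/8$ for all real $y$, it follows that
\begin{equation}\label{eq:err}
\dv_SX\ge2\langle X,\nu\rangle^2-\sigma\quad\Longrightarrow\quad W(S)\ge4\pi-2\int_S\sigma\,d\mu .
\end{equation}
For each possible degeneration we find $X$ and $\sigma$ with $\int_S\sigma\to0$, which contradicts the hypothesis.

In a chart where $g$ is uniformly equivalent to $\delta$, let $X_0=(x-p)/|x-p|_{g(p)}^2$. For the constant metric $g(p)$, the divergence of $X_0$ along a plane with unit normal $\nu$ is exactly $2\langle X_0,\nu\rangle^2$. For $g$ we therefore have
\begin{equation}\label{eq:sigma}
\dv_SX_0\ge2\langle X_0,\nu\rangle^2-\sigma_0,\qquad
\sigma_0=C\Big(\frac{|g(x)-g(p)|}{|x-p|^2}+\frac{|Dg(x)|}{|x-p|}\Big).
\end{equation}

Suppose first that a subsequence leaves every compact set. Fix a cutoff function $0\le\zeta\le1$, supported in the end and equal to $1$ outside a compact set.

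If the end is of type $a)$, choose $p\in S$ with $L=|p|$ maximal, so that $L\to\infty$, and take $X=\zeta X_0$. Since $\zeta\ge\zeta^2$, we may use $\sigma=\zeta\sigma_0+|\nabla\zeta||X_0|$. The second term is $O(1/L)$ and is supported in a fixed compact set, so its integral tends to zero. Let
$$\omega(s)=\sup_{|x|\ge s}\big(|h|+|x||Dh|\big).$$
Where $|x-p|\le L/2$ we have $\sigma_0\le C\omega(L/2)/(L|x-p|)$. On the rest of $S\cap\{\zeta>0\}$ we have $\sigma_0\le C\omega(|x|)/(L|x|)$. Summing the quadratic area bound over dyadic annuli about $p$ and about the origin, we get
$$\int_S\zeta\sigma_0\,d\mu\le C\omega(L/2)+\frac CL\sum_{1\le2^j\le L}2^j\omega(2^j)\longrightarrow0 .$$

If the end is of type $b)$, choose $p\in S$ tending to infinity, and let $\rho$ be the distance from $p$ in the model manifold. Hessian comparison gives $\nabla^2\rho\ge(g-d\rho\otimes d\rho)/\rho$ in the end. Hence $X=\zeta\nabla\rho/\rho$ satisfies the inequality in \eqref{eq:err} with $\sigma=|\nabla\zeta|/\rho$, and again $\int_S\sigma\to0$.

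So the $S_k$ lie in a compact set, and \eqref{eq:area} bounds their areas. Finally, suppose that $\diam S_k\to0$ along a subsequence. In a global chart \eqref{eq:sigma} gives $\sigma_0\le C/|x-p|$ on $S$, whence $\int_S\sigma_0\le C\diam S\to0$.
\end{pf}

\subsection{Existence, regularity and embeddedness of minimizers}

Assume now that $M$ contains no closed minimal surface. In the next three lemmas, $S_k$ is a sequence of embedded spheres in a fixed compact set, with
\begin{equation}\label{eq:seq}
W(S_k)\to\beta,\qquad\sup_k|S_k|<\infty,\qquad\inf_k\diam S_k>0 .
\end{equation}
By the Gauss equation and the Gauss--Bonnet theorem, $\int_{S_k}|A|^2\le4W(S_k)+C|S_k|\le C$.

We may regard the compact set as part of a closed manifold, isometrically embedded in some $\R^N$. The good gauge extraction lemma of \cite[Section 4]{MR1} applies to spheres with bounded area, bounded $\int|A|^2$ and diameter bounded below. For a subsequence, it gives conformal parametrizations $f_k:\Sp^2\to S_k$ and a finite set $Z\subset\Sp^2$ such that, with $f_k^*g=e^{2u_k}g_{\Sp^2}$, the functions $u_k$ are locally uniformly bounded on $\Sp^2\setminus Z$.

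It follows that $\Delta f_k$ is locally bounded in $L^2$ there. Passing to a further subsequence, $f_k\to f$ locally uniformly and weakly in $W^{2,2}_{loc}(\Sp^2\setminus Z)$, and $Df_k\to Df$ almost everywhere. The limit is conformal, with $f^*g=e^{2u}g_{\Sp^2}$ and $u\in L^\infty_{loc}(\Sp^2\setminus Z)$. It has finite area and finite $\int|A|^2$. The outer normals of $S_k$ may be assumed to converge almost everywhere to a unit normal $\nu$ of $f$, and then
\begin{equation}\label{eq:weakH}
e^{u_k}H_k\rightharpoonup e^uH\quad\text{weakly in }L^2_{loc}(\Sp^2\setminus Z).
\end{equation}
In particular $W(f)\le\beta$.

The next lemma expresses the familiar principle that limits of embedded surfaces in dimension three do not branch; compare \cite{Li}.

\begin{lem}\label{lem:branch}
The map $f$ belongs to $W^{2,2}\cap W^{1,\infty}(\Sp^2)$, and $u\in L^\infty(\Sp^2)$.
\end{lem}

\begin{pf}
Let $z$ be a conformal coordinate centered at a point of $Z$. We use Theorem 3.1 of \cite{KL} on isolated singularities of conformal immersions with finite area and finite $\int|A|^2$. It states that $f$ is of class $W^{2,2}$ near $0$, and that $u-(m-1)\log|z|$ is bounded for some integer $m\ge1$. Its proof shows that, for some $r_j\to0$, the maps $r_j^{-m}(f(r_jz)-f(0))$ converge locally uniformly to $cz^m$, with $c\ne0$ and with $\C$ identified with a plane in $T_{f(0)}M$. We must show that $m=1$.

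Use a chart on $M$ centered at $f(0)$, in which this plane is $\C\times\{0\}\subset\C\times\R$. Take first $j$ and then $k$ large, and rescale $f_k$. This gives a smooth embedding $\phi=(\phi',\phi_3)$ of the annulus $\{\frac12\le|z|\le2\}$ into $\C\times\R$ with $|\phi'(z)-z^m|<\frac1{10}$.

Let $s$ be a regular value of $|\phi'|$ close to $1$. Then $\{|\phi'|=s\}$ is a finite union of Jordan curves which separates the two boundary circles, so one of these curves winds once around $0$. Its image under $\phi$ is a Jordan curve on a cylinder, and winds $m$ times around the axis. A Jordan curve on a cylinder has winding number $0$ or $\pm1$. Hence $m=1$.
\end{pf}

\begin{lem}\label{lem:smooth}
The map $f$ is a smooth immersion with $W(f)=\beta$ and $H>0$.
\end{lem}

\begin{pf}
Identify $M$ with $\R^3$. We claim that $W(\Phi)\ge\beta$ for every $\Phi\in W^{2,2}\cap W^{1,\infty}(\Sp^2,\R^3)$ whose Jacobian is bounded away from zero. This is the approximation argument of \cite{SU}, see also \cite[Section 2]{KL}. By the Poincar\'e inequality, the mean oscillation of $D\Phi$ on discs of radius $r$ tends to zero uniformly as $r\to0$. So the differential of the mollification $\Phi_r$ is everywhere close to nearby values of $D\Phi$. Thus the $\Phi_r$ are smooth immersions with uniformly bounded and uniformly non-degenerate differentials. They converge to $\Phi$ in $W^{2,2}$, and hence $\beta\le W(\Phi_r)\to W(\Phi)$.

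By Lemma \ref{lem:branch}, the claim applies to $f$ and to all its small variations in $W^{2,2}\cap W^{1,\infty}$. Therefore $W(f)=\beta$ and $f$ is a weak Willmore immersion. The regularity theorem of \cite{MR2} states that a Lipschitz, conformal, weak Willmore immersion with $A\in L^2$ and $u\in L^\infty$ is smooth. So $f$ is a smooth immersion and solves
\begin{equation}\label{eq:EL}
\Delta H+\big(|A^\circ|^2+\mathrm{Ric}(\nu,\nu)\big)H=0 .
\end{equation}

Proposition \ref{pro:hull}, applied to $S_k$, gives
$$\beta\le W^+(S_k)=W(S_k)-\frac14\int_{S_k}(H_k^-)^2\,d\mu .$$
Hence $\int(H_k^-)^2\to0$, and \eqref{eq:weakH} yields $H\ge0$. Since $f$ is not minimal, the strong maximum principle for \eqref{eq:EL} gives $H>0$.
\end{pf}

\begin{lem}\label{lem:emb}
The immersion $f$ is an embedding.
\end{lem}

\begin{pf}
Suppose that $f(p)=f(q)$ with $p\neq q$. We move the sheet through $q$ by $\pm t$. On average this costs $O(t^2)$ in energy, but it hides an area of order at least $t$ on the sheet through $p$.

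Choose global coordinates $(y',y_3)$ with $f(q)=0$, and disjoint discs $D_p\ni p$ and $D_q\ni q$, such that $f(D_q)$ is a graph $y_3=w(y')$. Take $\zeta\in C_c^\infty(D_q)$ with $\zeta=1$ near $q$. For small $t>0$, choose $\tilde f$ with $\|\tilde f-f\|_{C^2}\le t^2$ such that both immersions
$$f_\pm=\tilde f\pm t\zeta e_3$$
are generic. This is possible because each of the two conditions is open and dense. Both immersions have $H\ge c>0$, and Taylor expansion gives
$$W(f_+)+W(f_-)\le2\beta+Ct^2 .$$

Write $\tilde f(D_q)$ as a graph $y_3=\tilde w(y')$. For a small fixed $r>0$ consider the slab
$$T=\{|y'|<r,\ |y_3-\tilde w(y')|<t\}.$$
If $y\in T$ lies on neither $f_+(\Sp^2)$ nor $f_-(\Sp^2)$, the linear homotopy from $f_-$ to $f_+$ passes through $y$ exactly once, transversally. The winding numbers of $f_+$ and $f_-$ about $y$ thus differ by one. So $y$ cannot lie in the unbounded complementary components of both surfaces.

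The smooth function $\theta=f_3-w(f')$, defined near $p$, vanishes at $p$. The set $G$ of points of $D_p$ with $|f'|<r/2$ and $|\theta|<t/2$ therefore has area at least $ct$. Indeed, it contains a strip of width $ct$ if $d\theta(p)\ne0$, and a disc of radius $c\sqrt t$ if $d\theta(p)=0$.

For $z\in G$ we have $f_+(z)=f_-(z)\in T$. By the previous paragraphs, the normal at $z$ with $H>0$ cannot be exposed for both $f_+$ and $f_-$. The opposite normal contributes nothing to $W^+$. Proposition \ref{pro:hull} now gives
$$2\beta\le W^+(f_+)+W^+(f_-)\le W(f_+)+W(f_-)-ct\le2\beta+Ct^2-ct,$$
which is false for small $t$.
\end{pf}

\noindent{\sc Proof of Theorem \ref{thm:main}}.\enspace
Part $i)$, and the topological statement in $ii)$, follow from Lemma \ref{lem:HI}. Assume that $M$ contains no closed minimal surface. By Proposition \ref{pro:hull} there are embedded spheres $S_k$ which satisfy \eqref{eq:area} with $\e=1$ and have $W(S_k)\to\beta$. If $\beta<4\pi$, Proposition \ref{pro:apriori} shows that they lie in a compact set and satisfy \eqref{eq:seq}. Lemmas \ref{lem:smooth} and \ref{lem:emb} then produce an embedded minimizing sphere with $H>0$. In particular $\beta>0$ in all cases.

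Now let $f_0:\Sigma\to M$ be any minimizer, allowing also $\beta=4\pi$. Approximate it in $C^2$ by generic immersions, and apply Proposition \ref{pro:hull} to the $k$-th one with $\e=1/k$. The resulting spheres $S_k$ have $W(S_k)\to\beta$. They are minimal outside shrinking neighborhoods of $f_0(\Sigma)$, so they stay inside a fixed leaf. Their areas are bounded by \eqref{eq:area}. Their diameters are bounded below because they enclose surfaces converging to $f_0$. Hence a subsequence converges as above to an embedded minimizing sphere $S$ with $H_S>0$. By \eqref{eq:weakH}, $H_S$ would vanish on $S\setminus f_0(\Sigma)$. Therefore $S\subset f_0(\Sigma)$.

At almost every point of $\Sigma_0=f_0^{-1}(S)$ the two surfaces agree to second order, so that $|H_{f_0}|=H_S\circ f_0$ there. The area formula gives
$$\frac14\int_{\Sigma_0}|H_{f_0}|^2\,d\mu\ge W(S)=\beta=W(f_0),$$
and so $H_{f_0}=0$ on the open set $\Sigma\setminus\Sigma_0$. The continuous function $|H_{f_0}|$ thus takes no value strictly between $0$ and $\min H_S$. Since $\Sigma$ is connected and $\beta>0$, it never vanishes, and $\Sigma_0=\Sigma$. Then $f_0:\Sigma\to S$ is a covering of a sphere, hence a diffeomorphism.

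Finally, let $\Omega$ be a bounded smooth domain containing $S$. Let $\varphi\ge0$ be a compactly supported Lipschitz function equal to $1$ on $\Omega$. Fatou's lemma and \eqref{eq:area} give
$$|S|\le\liminf_k\int_{S_k}\varphi\,d\mu\le\int_M|\nabla\varphi|\,dV .$$
Letting $\varphi$ approach the characteristic function of $\Omega$, we obtain $|S|\le|\partial\Omega|$.
\rule{2mm}{2mm}\medskip

\noindent{\sc Proof of Theorem \ref{thm:compact}}.\enspace
The manifold $(\R^3,\delta+h)$ is admissible. If $\beta<4\pi$, Theorem \ref{thm:main} gives an embedded minimizing sphere. If $\beta=4\pi$, any round sphere disjoint from the support of $h$ is a minimizer.
\rule{2mm}{2mm}

\section{Proof of Theorem \ref{thm:sharp}}

\subsection{Failure of existence at the critical decay rate}

Let $\lambda:[0,\infty)\to(0,1]$ be smooth, with bounded derivative, and equal to $1$ outside the intervals $[2^j,2^j+1]$, $j\ge1$. Choose it so that its minimum on the $j$-th interval is $1/(j+1)$. With $s=|x|$, put
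$$v(s)=\int_s^\infty\frac{1-\lambda(r)}r\,dr,\qquad g=e^{2v}\delta .$$
The function $v$ is constant near the origin, and $v$, $v'$, $v''$ are $O(1/s)$. The scalar curvature is
$$R=e^{-2v}\Big(\frac{2(1-\lambda^2)}{s^2}-\frac{4\lambda'}s\Big),$$
which is positive at the minima of $\lambda$ in these intervals.

By \eqref{eq:conf}, the sphere $\{|x|=s\}$ has $H=2e^{-v}\lambda(s)/s>0$ and $W=4\pi\lambda(s)^2$. Hence $\beta=0$. On the other hand, these spheres foliate $\R^3\setminus\{0\}$, so the maximum principle excludes closed minimal surfaces. This proves $i)$.

\subsection{Failure of existence when the infimum is $4\pi$}

Write $\langle x\rangle=(1+|x|^2)^{1/2}$, so that $v=-\e\langle x\rangle^{-1/2}$, and let $g=e^{2v}\delta$. Apart from $W_g$, all quantities below are euclidean, $\|\cdot\|$ is the norm of $L^2(\Sigma)$, and $c$, $C$ are absolute constants. A computation gives
\begin{equation}\label{eq:v}
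|\nabla v|\le\e\langle x\rangle^{-3/2},\qquad
\Delta v=\frac\e4(6+|x|^2)\langle x\rangle^{-9/2}\ge\frac\e4\langle x\rangle^{-5/2}.
\end{equation}
Suppose that some closed surface has $W_g\le4\pi$. Then $\beta$ is attained, either by that surface or by Theorem \ref{thm:main}. The same theorem yields an embedded sphere $\Sigma=\partial\Omega$ with $W_g(\Sigma)\le4\pi$. Setting $b=\partial_\nu v$, we have $W_g(\Sigma)=\|H/2+b\|^2$.

By \cite[(1.3)]{Si}, $|\Sigma\cap B_r|\le CW(\Sigma)r^2$ for every ball of radius $r$. With \eqref{eq:v} this gives $\|b\|^2\le C\e^2W(\Sigma)$. For small $\e$ the triangle inequality then yields
$$D^2:=W(\Sigma)-4\pi=\tfrac12\|A^\circ\|^2\le C\e .$$
Define $\rho$ by $|\Sigma|=4\pi\rho^2$. By the theorem of De Lellis and M\"uller \cite[Theorem 1.1]{DM}, $\|H-2/\rho\|\le CD$, and $\Sigma$ has a parametrization uniformly within $CD\rho$ of a round sphere of radius $\rho$. In particular $\rho\le\diam\Sigma\le3\rho$ and $|\Omega|\ge\rho^3$.

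Let $p\in\Sigma$ maximize $|x|$, and put $L=\langle p\rangle$. Then
\begin{equation}\label{eq:I}
I:=\frac1\rho\int_\Sigma b\,d\mu=\frac1\rho\int_\Omega\Delta v\,dx\ge\frac\e4\rho^2L^{-5/2}.
\end{equation}

Assume first that $\rho\le L/10$. From
$$0\ge W_g(\Sigma)-4\pi=D^2+\int_\Sigma Hb\,d\mu+\|b\|^2\ge D^2+2I-CD\|b\|$$
we get $I\le C\|b\|^2$. Since $\langle x\rangle\ge L/2$ on $\Sigma$, this gives $I\le C\e^2\rho^2L^{-3}$. For small $\e$ this contradicts \eqref{eq:I}, because $L\ge1$.

Assume now that $\rho>L/10$, so that $I\ge c\e\rho^{-1/2}$. Put $Y=\langle x-p,\nu\rangle/|x-p|^2$. Identity \eqref{eq:div}, with $X=(x-p)/|x-p|^2$, reads $\int HY=2\pi+2\|Y\|^2$. Expanding the squares, we find
$$\|H/2-2Y\|^2=D^2,\qquad W_g(\Sigma)-4\pi=\|H/2+b-2Y\|^2+4\int_\Sigma bY\,d\mu .$$
The first identity gives $\|Y-\frac1{2\rho}\|\le CD$. The second gives $\int bY\le0$, and hence
$$\frac I2\le\int_\Sigma|b|\,\Big|Y-\frac1{2\rho}\Big|\,d\mu .$$
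We split this integral at $|x|=s:=\sqrt\e\,\rho$. Since $|p|\ge\rho/2$, we have $|Y|\le4/\rho$ where $|x|\le s$. By \eqref{eq:v} and the quadratic area bound,
$$\int_{\Sigma\cap\{|x|\le s\}}|b|\,d\mu\le C\e s^{1/2},\qquad\int_{\Sigma\cap\{|x|>s\}}b^2\,d\mu\le C\e^2s^{-1}.$$
Therefore
$$I\le C\e\big(s^{1/2}\rho^{-1}+Ds^{-1/2}\big)\le C\e^{5/4}\rho^{-1/2}.$$
For small $\e$ this contradicts $I\ge c\e\rho^{-1/2}$. So every closed surface has $W_g>4\pi$, and Theorem \ref{thm:sharp} is proved.

\begin{thebibliography}{MSY}

\bibitem[CL]{CL} J. Chen, Y. Li, \emph{Bubble tree of branched conformal mappings and applications to the Willmore functional}, Amer. J. Math. 136 (2014).

\bibitem[DM]{DM} C. De Lellis, S. M\"uller, \emph{Optimal rigidity estimates for nearly umbilical surfaces}, J. Differential Geom. 69 (2005), 75--110.

\bibitem[EK]{EK} M. Eichmair, T. Koerber, \emph{Large area-constrained Willmore surfaces in asymptotically Schwarzschild 3-manifolds}, J. Differential Geom. 127 (2024).

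\bibitem[HI]{HI} G. Huisken, T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001), 353--437.

\bibitem[KL]{KL} E. Kuwert, Y. Li, \emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$}, Comm. Anal. Geom. 20 (2012); arXiv:1007.3967.

\bibitem[KMS]{KMS} E. Kuwert, A. Mondino, J. Schygulla, \emph{Existence of immersed spheres minimizing curvature functionals in compact 3-manifolds}, Math. Ann. 359 (2014), 379--425.

\bibitem[LM]{LM} T. Lamm, J. Metzger, \emph{Minimizers of the Willmore functional with a small area constraint}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013); arXiv:1201.1887.

\bibitem[LMS]{LMS} T. Lamm, J. Metzger, F. Schulze, \emph{Foliations of asymptotically flat manifolds by surfaces of Willmore type}, Math. Ann. 350 (2011), 1--78.

\bibitem[Li]{Li} Y. Li, \emph{Some remarks on Willmore surfaces embedded in $\R^3$}, arXiv:1504.03780.

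\bibitem[Lo]{Lo} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. 140 (1994), 655--683.

\bibitem[MSY]{MSY} W. Meeks, L. Simon, S.-T. Yau, \emph{Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. 116 (1982), 621--659.

\bibitem[MY]{MY} W. Meeks, S.-T. Yau, \emph{Topology of three-dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980), 441--484.

\bibitem[Men]{Men} D. Mengesha, \emph{Willmore minimizers in manifolds of positive Ricci curvature}, arXiv:2611.39998.

\bibitem[Mon]{Mon} A. Mondino, \emph{Some results about the existence of critical points for the Willmore functional}, Math. Z. 266 (2010), 583--622.

\bibitem[MR1]{MR1} A. Mondino, T. Rivi\`ere, \emph{Immersed spheres of finite total curvature into manifolds}, Adv. Calc. Var. 7 (2014), 493--538; arXiv:1305.6205.

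\bibitem[MR2]{MR2} A. Mondino, T. Rivi\`ere, \emph{Willmore spheres in compact Riemannian manifolds}, Adv. Math. 232 (2013); arXiv:1203.5501.

\bibitem[MS]{MS} A. Mondino, J. Schygulla, \emph{Existence of immersed spheres minimizing curvature functionals in non-compact 3-manifolds}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014); arXiv:1201.2165.

\bibitem[MT]{MT} A. Mondino, A. Templeton-Browne, \emph{Some rigidity results for the Hawking mass and a lower bound for the Bartnik capacity}, J. London Math. Soc. 106 (2022); arXiv:2107.08110.

\bibitem[SU]{SU} R. Schoen, K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983), 253--268.

\bibitem[SWW]{SWW} Y. Shi, G. Wang, J. Wu, \emph{On the behavior of quasi-local mass at the infinity along nearly round surfaces}, Ann. Global Anal. Geom. 36 (2009).

\bibitem[Si]{Si} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.

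\end{thebibliography}
\end{document}
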